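\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\M}{\mathbf M}
\newcommand{\F}{\mathbf F}
\newcommand{\B}{\mathbf B}
\newcommand{\Si}{\Sigma}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
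\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Multiplicity in all dimensions]{On the multiplicity of min-max minimal hypersurfaces in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in a closed Riemannian manifold of any dimension at least three, the $k$-width is realized by a minimal hypersurface with optimal regularity and index at most $k$, each component of which is two-sided with multiplicity one unless its two-sided cover is stable. A smooth exceptional component is moreover degenerate. In particular, multiplicity one holds for the whole volume spectrum under positive Ricci curvature in every dimension. This extends X.~Zhou's theorem beyond dimension seven and confirms two expectations of Y.~Li.

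The proof uses no bumpy metric theorem. We push sweepouts away from one varifold at a time, using a constant mean curvature functional whose sign is adapted to that varifold, and then glue the local deformations.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $(M^{n+1},g)$ be a closed connected Riemannian manifold with $n+1\ge3$. Its volume spectrum $\{\om_k(M,g)\}_{k\ge1}$, studied by Gromov \cite{Gromov}, Guth \cite{Guth} and Marques--Neves \cite{MN17}, consists of the min-max values of area over $k$-parameter sweepouts by mod $2$ cycles. The theory of Almgren, Pitts \cite{Pitts} and Schoen--Simon \cite{SS} gives (see \cite{MN16,Li})
\begin{equation}\label{E:realization}
\om_k(M,g)=\sum_{i=1}^l m_i\Area(\Si_i).
\end{equation}
Here the multiplicities $m_i$ are positive integers, and the $\Si_i$ are disjoint, connected, closed minimal hypersurfaces with \emph{optimal regularity}. That is, each $\Si_i$ is smooth and embedded outside a closed set of Hausdorff dimension at most $n-7$.

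For $3\le n+1\le7$, Zhou \cite{Zhou} proved the Multiplicity One Conjecture of Marques--Neves: in a bumpy metric the $\Si_i$ can be taken two-sided with $m_i=1$. By approximation, for an arbitrary metric in those dimensions, higher multiplicity is confined to degenerate stable components; see \cite[Theorem 1]{Li}. The proof depends on the finiteness of the set of minimal hypersurfaces of bounded area and index in a bumpy metric. No such finiteness is known in general once singularities are allowed.

Our main theorem removes the upper bound on the dimension. We write $\hS$ for the \emph{two-sided cover} of $\Si$. It is the regular part $\reg\Si$ with a choice of unit normal if $\reg\Si$ is two-sided, and the connected double cover formed by the unit normals otherwise. Stability and index refer to compactly supported variations of the regular part.

\begin{theoremA}
Let $(M^{n+1},g)$ be a closed connected Riemannian manifold with $n+1\ge3$, and let $k\ge1$. There is a realization \eqref{E:realization} with $\sum_i\ind(\Si_i)\le k$ in which every component satisfies one of the following:
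\begin{enumerate}[label=(\alph*)]
\item $\Si_i$ is two-sided and $m_i=1$;
\item $\hS_i$ is stable, and either $\Si_i$ has a singular point or the lowest eigenvalue of the Jacobi operator of $\hS_i$ is zero.
\end{enumerate}
Moreover, $m_i$ is even whenever $\Si_i$ is one-sided.
\end{theoremA}

\begin{remark}
The closest earlier result valid in all dimensions is due to Y.~Li \cite{Li}. He found a realization with index at most $k$ in which the components with $m_i\ge3$ are stable, and he expected the same for $m_i=2$. Theorem A confirms this. Alternative (b) cannot be dropped, by the examples of Wang--Zhou \cite{WZ}. For the Allen--Cahn version of the conjecture in dimensions at most seven, see \cite{CM,LLWWWW}.
\end{remark}

Under positive Ricci curvature no two-sided cover is stable. Together with the Weyl law of Liokumovich--Marques--Neves \cite{LMN}, this gives the first part of the next result.

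\begin{theoremB}
Let $M^{n+1}$ be closed and connected, with $n+1\ge3$.
\begin{enumerate}[label=(\alph*)]
\item If $\Ric_g>0$, then for every $k$ there is a connected two-sided minimal hypersurface $\Si^k$ with optimal regularity such that
\[
\Area(\Si^k)=\om_k(M,g),\qquad \ind(\Si^k)\le k.
\]
In particular $k^{-\frac1{n+1}}\Area(\Si^k)\to a(n)\Vol(M)^{\frac n{n+1}}$, where $a(n)$ is the constant in the Weyl law.
\item If $g$ is bumpy, then each component in Theorem A is two-sided with multiplicity one, unless it is singular and its two-sided cover is stable.
\end{enumerate}
\end{theoremB}

\begin{remark}
For $n+1\ge8$, part (a) was known when $k=1$ \cite{Zhou17,RL,Bellettini}. For general $k$, Li \cite{Li} proved that the multiplicity is at most two and expected it to be one.
\end{remark}

\begin{remark}
We do not prove multiplicity one for generic metrics when $n+1\ge9$. Part (b) reduces that problem to showing that a generic metric has no singular minimal hypersurface with stable two-sided cover. In dimension eight this follows from the generic regularity theorem of Li--Wang, who already deduced generic multiplicity one in that dimension \cite[Theorem 5.2]{LW}. In higher dimensions, part (b) and the theorem of Carlotto--Li--Wang \cite{CLW} show that, for a generic metric, an exceptional component must have a singular point that is not strongly isolated.
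\end{remark}

We also obtain the weighted index bound, proved in \cite{Zhou} for $n+1\le7$, in all dimensions.

\begin{theoremC}
For any metric and any $n+1\ge3$, the realization in Theorem A satisfies
\[
\sum_{\Si_i\text{ two-sided}}m_i\ind(\Si_i)+\sum_{\Si_i\text{ one-sided}}\frac{m_i}2\ind(\hS_i)\le k.
\]
\end{theoremC}

\subsection{Sketch of the proof}
As in \cite{Zhou,Li}, we add a small volume term to the area and compare the sheets of the resulting critical points. Suppose that boundaries $\partial\Om_j$ of constant mean curvature $c_j\to0$ converge to $2\Si$. If $\Om_j$ is the thin region between the two sheets, their separation produces a positive supersolution of the Jacobi equation, so $\Si$ is stable. If $\Om_j$ is the complement, one gets a subsolution, which says nothing against instability. Thus each unwanted varifold $V$ can be excluded by choosing correctly between $\Om$ and $M\setminus\Om$. However, the correct choice depends on $V$, and the varifolds to be excluded need not be isolated.

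We therefore work near one $V$ at a time. The absence of nearby critical points is not enough by itself, since a family may drift away from $V$ without losing area. To prevent this we add a penalty $t\int f$, where $f$ vanishes on the support of $V$. We then decrease $t$ while deforming the family, keeping it below a line in the plane with coordinates $(\int f,\Area)$. The line rotates about a fixed point as $t$ decreases. When it is nearly horizontal, the whole family has area less than $\om_k$.

The area gained in this way is a large multiple of the area that any member loses along the way. This margin lets us glue the local deformations by induction on the skeleta of a sweepout. Deforming cell by cell follows the hierarchical deformations of Song \cite{Song} and Li \cite{Li}.

\subsection{Outline of the paper}
Section \ref{S:pairs} recalls the regularity theory that we use. Section \ref{S:deformation} proves a local form of the Almgren--Pitts deformation argument. Section \ref{S:avoidable} introduces avoidable varifolds and treats regularity and the index. Section \ref{S:multiplicity} treats multiplicity. Section \ref{S:spectrum} proves Theorems A, B and C.

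\section{Almost minimizing pairs}\label{S:pairs}

\subsection*{Notations}
Fix $k$ and put $\om=\om_k(M,g)$. Let $\C$ be the space of Caccioppoli sets in $M$, with symmetric difference written as $+$. Let $\Z=\partial\C$ be the space of mod $2$ boundaries. We write $\M$ for mass, $|T|$ for the varifold of a cycle $T$, and $\|W\|$ for the weight of a varifold $W$. We write $\F$ for the varifold metric and $\B_\rho(V)$ for its open balls.

A map into $\C$ or $\Z$ is called \emph{continuous} if it is continuous in both the flat and the varifold topologies. The map $\partial:\C\to\Z$ is a double cover \cite[Section 5]{MN21}. A continuous map $\Phi:X\to\Z$ is a $k$-sweepout if $\Phi^*\bar\lambda^k\ne0$, where $\bar\lambda$ generates $H^1(\Z;\mathbb Z_2)$. The width $\om$ is the infimum of $\max\M(\Phi)$ over such maps. By \cite[Corollary 3.12]{MN17} and restriction to the $k$-skeleton, it suffices to use continuous maps on $k$-dimensional cubical complexes.

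For $E\in\C$ put $[E]=\Vol(E)+\M(\partial E)$. We use two interpolation results, which hold in all dimensions. They are stated for cycles in \cite[Proposition 3.7]{MN21} and \cite[Theorem 3.10]{MN17}, and they lift to $\C$. Here $I=[0,1]$.
\begin{enumerate}[label=(I\arabic*)]
\item A continuous map $I^j\to\C$ can be deformed to a $[\,\cdot\,]$-continuous map by a continuous homotopy that moves each value arbitrarily little.
\item If $[E]$ is small, then $\emptyset$ and $E$ are joined by a $[\,\cdot\,]$-continuous path along which $[\,\cdot\,]\le C[E]$.
\end{enumerate}

A \emph{pair} is $P=(W,\Om)$, where $W$ is an $n$-varifold, $\Om\in\C$ and $\|\partial\Om\|\le\|W\|$. Such pairs also appear in \cite[Appendix C]{Zhou}. We use the distance $\F(W,W')+\Vol(\Om+\Om')$, for which the pairs with $\|W\|(M)\le a$ form a compact set. A set $\Om$ is identified with the pair $(|\partial\Om|,\Om)$.

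\subsection{Critical pairs}
Fix a smooth function $f:M\to[0,1]$ and open sets $N'\subset\subset N\subset M$; we allow $N'=N=M$. For $t,c\in[0,1]$ let $g_t=(1+tf)^{2/n}g$ and
\begin{equation}\label{E:functional}
\A_{t,c}(W,\Om)=\|W\|(M)+t\|W\|(f)+c\Vol_{g_t}(M\setminus\Om).
\end{equation}
Up to an additive constant, this is the functional $\A^c$ of Zhou--Zhu \cite{ZZ} for the metric $g_t$. We regard $W$ as a varifold in $(M,g_t)$ by multiplying it by $1+tf$. Distances are always measured in $g$.

A pair is \emph{stationary in $N$} if the derivative of $\A_{t,c}$ vanishes along the flow of every vector field $X$ compactly supported in $N$. In the metric $g_t$ this reads
\begin{equation}\label{E:stationary}
\de W(X)=c\int_{\partial\Om}\langle X,\nu_\Om\rangle,
\end{equation}
where $\nu_\Om$ is the outer normal. In particular $W$ has $c$-bounded first variation in $N$.

Write $\A=\A_{t,c}$. An \emph{$(\ep,\de)$-deformation} of $\Om$ in a small open set $U$ is a sequence $\Om=\Om_0,\dots,\Om_q$ such that
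\[
\spt(\Om_i+\Om)\subset U,\quad [\Om_i+\Om_{i-1}]\le\de,\quad \A(\Om_i)\le\A(\Om)+\de,\quad \A(\Om_q)<\A(\Om)-\ep .
\]
A varifold $W$ is \emph{almost minimizing in $U$} if, for every $\ep>0$, there are $\de>0$ and a set $\Om$ with $|\partial\Om|\in\B_\ep(W)$ that has no $(\ep,\de)$-deformation in $U$. For $c>0$ this implies the notion of \cite{ZZ} in every $U'\subset\subset U$, by \cite[Proposition 5.3]{ZZ}. For $c=0$ and concentric annuli $U'\subset\subset U$, it implies the usual mod $2$ notion in $U'$, by the isoperimetric inequality and \cite[3.9]{Pitts}.

Let $L=3^k$. An \emph{$r$-family} consists of $L$ open subsets $U_1,\dots,U_L$ of $N'$, each of diameter less than $r$, with
\[
\dist(U_a,U_b)>\min\{\diam U_a,\diam U_b\}\quad\text{for }a\ne b.
\]

\begin{definition}
A pair $(W,\Om)$ is \emph{$r$-critical} for $\A_{t,c}$ if it is stationary in $N$ and $W$ is almost minimizing in at least one member of every $r$-family.
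\end{definition}

The $r$-critical pairs form a closed set. An $r$-critical pair is almost minimizing in all sufficiently small annuli about each point of $N'$. Otherwise we could choose $L$ annuli in which it is not, each with outer radius less than a quarter of the inner radius of the previous one, and these would form an $r$-family.

\subsection{Regularity and sheeting}
For $c>0$, a \emph{$c$-hypersurface} is a closed subset of an open set that has bounded first variation and the following structure. Outside a closed set of dimension at most $n-7$, it is a smooth two-sided immersed hypersurface of constant mean curvature $c$, whose sheets may touch, on an $\mathcal H^n$-null set, but do not cross. It is \emph{stable} if the Jacobi form of this immersion is nonnegative.

\begin{theorem}\label{T:regularity}
\begin{enumerate}[label=(\alph*)]
\item \textup{(\cite{Pitts,SS}; see \cite[Theorem 2.11]{MN17})} Let $c=0$. A stationary varifold in $M$ that is almost minimizing in small annuli equals $\sum m_i|\Si_i|$, with $m_i,\Si_i$ as in \eqref{E:realization}. Each $\reg\Si_i$ is connected \cite{Ilmanen}.
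\item \textup{(\cite[Section 6]{ZZ}, \cite[Section 3]{Dey})} Let $c>0$. If $W$ has $c$-bounded first variation in $U$ and is almost minimizing in small annuli about each point of $U$, then $W=|S|$ in $U$ for a $c$-hypersurface $S$.
\item \textup{(\cite[Proposition 5.8, Lemma 5.9]{ZZ}, \cite[Section 3]{Dey})} Let $c>0$, let $W$ have $c$-bounded first variation and be almost minimizing in $U$, and let $K\subset U$ be compact. Then there is a varifold $W^*$ with the same two properties that equals $W$ outside $K$ and is a stable $c$-hypersurface in the interior of $K$.
\end{enumerate}
\end{theorem}

In (b) and (c), almost minimizing may be taken in the sense of \cite{ZZ}. The references impose the first variation bound on all of $M$, but their proofs are local.

\begin{theorem}[\cite{SS,BW,BCW}; see {\cite[Section 3]{Dey}}]\label{T:sheeting}
Let $g_j\to g$ smoothly and $0<c_j\to0$. Let $S_j$ be stable $c_j$-hypersurfaces in $(U,g_j)$ with $|S_j|\to m|\Si|$, where $\Si$ is a smooth embedded minimal hypersurface in $U$. Then, on compact subsets and for large $j$, $S_j$ is locally a union of $m$ ordered smooth graphs over $\Si$ that converge smoothly to zero.
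\end{theorem}

This is usually stated for a fixed metric. The underlying sheeting estimates are proved in normal coordinates, and their constants depend on the metric only through bounds on finitely many derivatives (see \cite[Section 1]{SS} and \cite{BW}). Hence the metrics may vary as above.

\begin{lemma}\label{L:critical}
Let $c>0$, let $r$ be small, and let $(W,\Om)$ be $r$-critical. Then in $(N',g_t)$ we have $W=|S|=|\partial\Om|$ for a $c$-hypersurface $S$ whose mean curvature vector points into $\Om$. Moreover, $S$ is stable in at least one member of every $r$-family.
\end{lemma}

\begin{proof}
Theorem \ref{T:regularity}(b) gives $S$. By \eqref{E:stationary}, the vector measures $\vec H\,d\|S\|$ and $-c\,\nu_\Om\,d\|\partial\Om\|$ coincide. Since $|\vec H|=c>0$, the first assertion follows.

Suppose that $W$ is almost minimizing in a member $U$ of an $r$-family. Take a compact set $K\subset U'\subset\subset U$ and the varifold $W^*$ of Theorem \ref{T:regularity}(c) for $K\subset U'$. By part (b) of that theorem, $W^*$ is a $c$-hypersurface $S^*$ in $U'$.

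No component of the immersed regular part of $S$ or $S^*$ lies in $K$. Indeed, test the first variation of such a component with the gradient of a squared distance function, cutting off near the singular set. This bounds its area by $Cr$ times its area, which is impossible for small $r$. So every component meets $U'\setminus K$, where $S=S^*$. The singular sets are too small to disconnect a component, and unique continuation gives $S=S^*$. Thus $S$ is stable in the interior of $K$. Since $K$ is arbitrary, $S$ is stable in $U$.
\end{proof}

\section{A local deformation theorem}\label{S:deformation}

This section adapts the pull-tight and combinatorial arguments of \cite{Pitts}. We need to control each member of a family separately, and to bound how far it moves.

\subsection{Pull-tight}

\begin{lemma}\label{L:tight}
Let $\cR$ be a compact set of pairs, none of which is stationary in $N$ for $\A_{t_0,c_0}$. There are $s_0,\mu>0$ and a continuous family of maps $\Xi_s$ of the space of pairs, $0\le s\le s_0$, with the following properties. Each pair is moved by a diffeomorphism supported in $N$, and for all $(t,c)$ near $(t_0,c_0)$,
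\begin{align*}
\dist(\Xi_sP,P)\le s/\mu,\qquad \A_{t,c}(\Xi_sP)&\le\A_{t,c}(P)-\mu\dist(\Xi_sP,P)&&\text{for all }P,\\
\A_{t,c}(\Xi_sP)&\le\A_{t,c}(P)-s&&\text{for }P\in\cR .
\end{align*}
\end{lemma}

\begin{proof}
A finite partition of unity gives vector fields $X_P$ supported in $N$, depending continuously on $P$ in a compact neighborhood $\cR'$ of $\cR$, along which the derivative of $\A_{t_0,c_0}$ at $P$ is at most $-2$. By compactness, the derivative of $\A_{t,c}$ along the flow of $X_P$ starting at $P$ stays at most $-1$ up to some time $s_0$, for all $(t,c)$ near $(t_0,c_0)$.

Let $\chi$ be a cutoff function equal to $1$ on $\cR$ and supported in the interior of $\cR'$. Define $\Xi_sP$ by flowing along $X_P$ for time $s\chi(P)$. The functional drops by at least $s\chi(P)$, and $P$ moves by at most $Cs\chi(P)$. Take $\mu=1/C$.
\end{proof}

\subsection{Combinatorial deformation}
Fix a smooth function $\zeta:M\to[0,1]$ that vanishes on $N$.

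\begin{proposition}\label{P:deformation}
There is a constant $C_1$, independent of $r,t,c$, such that the following holds for small $r$. Let $\K$ be a compact set of pairs of mass at most $\om+1$, none of which is $r$-critical for $\A=\A_{t,c}$. Then there is $\eta>0$ such that, for all $\de>0$ and $j\le k$, every continuous $\Phi:I^j\to\C$ admits a continuous homotopy $H$ with $H(\cdot,0)=\Phi$ and
\begin{enumerate}[label=(\roman*)]
\item $\dist(H(x,s),\Phi(x))\le C_1r^n$;
\item $\A(H(x,s))\le\A(\Phi(x))+\de$;
\item $\A(H(x,1))\le\A(\Phi(x))-\eta$ whenever $\Phi(x)\in\K$;
\item $\F(\zeta|\partial H(x,s)|,\zeta|\partial\Phi(x)|)\le\de$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Part 1: choice of $\eta$.} Let $\cS\subset\K$ be the compact set of pairs that are stationary in $N$. For each $(W,\Om)\in\cS$ there is an $r$-family in no member of which $W$ is almost minimizing. By the monotonicity formula, the closure of each member has $\|W\|$-measure at most $Cr^n$.

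By compactness there are $\eta_1>0$ and a neighborhood $\cN$ of $\cS$ with the following property. Each set $\Om\in\cN$ has an $r$-family such that, for every member $U$,
\begin{equation}\label{E:local}
\|\partial\Om\|(U)\le2Cr^n,\quad\text{and $\Om$ has an $(\eta_1,\de')$-deformation in $U$ for every $\de'>0$.}
\end{equation}
Choose $\gamma>0$ so that the $3\gamma$-neighborhood of $\cS$ lies in $\cN$. Apply Lemma \ref{L:tight} to $\{P\in\K:\dist(P,\cS)\ge\gamma\}$, and choose $s_1\in(0,s_0]$ with $s_1/\mu\le\min\{\gamma,r^n\}$. Put $\eta=\frac12\min\{s_1,\eta_1\}$.

The homotopy begins with $\Xi_s\Phi$, $0\le s\le s_1$. If $\Phi(x)\in\K$, then either $\A$ drops by $s_1$ during this stage, or the endpoint is within $2\gamma$ of $\cS$. Next we use (I1) to pass to a $[\,\cdot\,]$-continuous map $\Psi$, moving each value by less than a small $\de'$. Below, the constants in $O(\de')$ do not depend on $\de'$.

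\textbf{Part 2: disjoint supports.} Subdivide $I^j$ into equal cubes, so small that $[\Psi(x)+\Psi(v)]\le\de'$ whenever $x$ lies in the star of a vertex $v$. Choose continuous functions $\chi_v:I^j\to[0,1]$, supported in the open star of $v$, with $\chi_v(x)=1$ whenever $v$ is a vertex nearest to $x$. Each support meets at most $3^k-1=L-1$ others.

Consider only the vertices with $\Psi(v)\in\cN$. By Lemma \ref{L:selection}, we can choose a member $U_v$ of the $r$-family of each such vertex so that $U_v\cap U_{v'}=\emptyset$ whenever $v\ne v'$ and the supports of $\chi_v,\chi_{v'}$ meet.

Take an $(\eta_1,\de')$-deformation $\Om_0,\dots,\Om_q$ of $\Psi(v)$ in $U_v$, and put $E^v_i=\Om_i+\Psi(v)$. By \eqref{E:local} and the bound $\A(\Om_i)\le\A(\Om_0)+\de'$, we have $[E^v_i]\le C'r^n+O(\de')$. By (I2), there is a $[\,\cdot\,]$-continuous path $\Gamma_v:I\to\C$ from $\emptyset$ to $E^v_q$, each value of which is within $O(\de')$ of some $E^v_i$. The last stage of the homotopy is
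\[
(x,s)\mapsto\Psi(x)+\sum_v\Gamma_v\big(s\chi_v(x)\big).
\]

\textbf{Part 3: estimates.} Fix $(x,s)$. At most $2^k$ vertices have $\chi_v(x)>0$. Up to an error $O(\de')$ in $[\,\cdot\,]$, the value above is $\Psi(x)+\sum_vE^v_{i(v)}$, where the sets $E^v_{i(v)}$ have disjoint supports in $N$. This gives (i) and (iv).

The functional $\A$ is Lipschitz for $[\,\cdot\,]$, and its changes on disjoint supports add. Hence the change of $\A$ in the last stage is
\[
\sum_v\Big(\A\big(\Psi(v)+E^v_{i(v)}\big)-\A(\Psi(v))\Big)+O(\de').
\]
Each summand is at most $\de'$, which gives (ii). Suppose that the first stage ended within $2\gamma$ of $\cS$ at $x$. Then a vertex $v$ nearest to $x$ has $\Psi(v)\in\cN$ and $\chi_v(x)=1$. At $s=1$ we may take $i(v)=q$, and that summand is less than $-\eta_1$. This gives (iii) once $\de'$ is small.
\end{proof}

\section{Avoidable varifolds and the Morse index}\label{S:avoidable}

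Put $\La=k+1$.

\begin{definition}\label{D:avoidable}
A varifold $V$ of mass $\om$ is \emph{avoidable} if, for every $\rho>0$, there are $\sigma,\ep_0>0$ with the following property. Let $0<\ep<\ep_0$ and $j\le k$, and let $\Phi:I^j\to\Z$ be continuous with
\[
|\Phi(x)|\in\B_\sigma(V),\qquad\M(\Phi(x))\le\om+\La\ep\qquad\text{for all }x.
\]
Then there is a continuous homotopy $H$ with $H(\cdot,0)=\Phi$ and, for all $x,s$,
\[
|H(x,s)|\in\B_\rho(V),\qquad\M(H(x,s))\le\M(\Phi(x))+\ep,\qquad\M(H(x,1))\le\om-\La\ep .
\]
\end{definition}

We show in Section \ref{S:spectrum} that some varifold of mass $\om$ is not avoidable. In this section and the next, we show that any such varifold satisfies Theorem A.

\begin{lemma}\label{L:regular}
A varifold $V$ of mass $\om$ that is not avoidable has the form $\sum m_i|\Si_i|$ of Theorem \ref{T:regularity}(a).
\end{lemma}

\begin{proof}
Take $N'=N=M$, $\zeta=0$ and $t=c=0$. Criticality then depends only on the varifold. If $V$ does not have the stated form, it is not $r$-critical for any $r$.

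Given $\rho$, choose $r$ with $C_1r^n<\rho/2$. Choose $\sigma<\min\{\rho/2,1\}$ so that the closed ball of radius $\sigma$ about $V$ contains no $r$-critical varifold. Apply Proposition \ref{P:deformation} to the pairs over this ball and to a lift of $\Phi$, with $\de=\ep$. The resulting homotopy is as in Definition \ref{D:avoidable} whenever $2\La\ep\le\eta$. So $V$ is avoidable.
\end{proof}

The next lemma uses the deformation of Marques--Neves \cite{MN16}.

\begin{lemma}\label{L:index}
If $V=\sum m_i|\Si_i|$ has mass $\om$ and $\sum_i\ind(\Si_i)>k$, then $V$ is avoidable.
\end{lemma}

\begin{proof}
There are vector fields $X_1,\dots,X_{k+1}$ on whose span the second variation of $V$ is negative definite. For $v\in\mathbb R^{k+1}$ let $\phi_v$ be the time-one flow of $\sum v_aX_a$, and put $a_W(v)=\|(\phi_v)_\#W\|(M)$. The function $a_W$ depends continuously on $W$ in $C^2$, and $a_V$ has a nondegenerate local maximum at $0$.

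Given $\rho$, we can therefore choose $R,\alpha,\sigma>0$ so that the following hold for $W\in\B_\sigma(V)$. On $\{|v|\le2R\}$ we have $(\phi_v)_\#W\in\B_\rho(V)$ and $D^2a_W\le-\alpha\,\mathrm{Id}$. The maximum point $p(W)$ of $a_W$ on this ball satisfies $|p(W)|<R/4$ and $a_W(p(W))<\om+\alpha R^2/4$.

Let $\Phi$ be as in Definition \ref{D:avoidable}. The function $p(x)=p(|\Phi(x)|)$ is continuous. Since $j<k+1$, it can be uniformly approximated by continuous maps that miss the origin. So there are arbitrarily small continuous maps $v:I^j\to\mathbb R^{k+1}$ with $v(x)\ne p(x)$ for all $x$.

Deform $(\phi_v)_\#\Phi(x)$ by first moving the parameter linearly from $0$ to $v(x)$. For small $v(x)$ this increases the mass by at most $\ep$. Then move it along the ray from $p(x)$ through $v(x)$, until its distance from $p(x)$ is $R$. By concavity the mass decreases along the ray, and it ends below $\om-\alpha R^2/4$. Take $\ep_0=\alpha R^2/(4\La)$.
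\end{proof}

\section{Components of higher multiplicity}\label{S:multiplicity}

We write $\cL=-\Delta-|A|^2-\Ric(\nu,\nu)$ for the Jacobi operator.

\begin{theorem}\label{T:multiplicity}
Let $V=\sum m_i|\Si_i|$ be as in Theorem \ref{T:regularity}(a), with mass $\om$. Suppose that a component $\Si$, of multiplicity $m$, satisfies one of the following:
\begin{enumerate}[label=(\Roman*)]
\item $\Si$ is one-sided and $m$ is odd;
\item $m\ge2$ and $\hS$ is unstable;
\item $m\ge2$, $\Si$ is smooth, and the lowest eigenvalue $\lambda_1$ of $\cL$ on $\hS$ is positive.
\end{enumerate}
Then $V$ is avoidable.
\end{theorem}

\subsection{Setup}
Fix one of the three cases. Choose neighborhoods $N'\subset\subset N$ of $\Si$, with $\overline N$ disjoint from the other components. Choose $\zeta$ equal to $0$ on $N$ and to $1$ near the other components. Choose $f$ with zero set $\spt\|V\|$, vanishing there to infinite order. For a varifold $W$, or a pair with first entry $W$, put
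\[
d=\F(W,V),\qquad b=\|W\|(f),\qquad z=\F(\zeta W,\zeta V),\qquad e=b+z+\big|\|W\|(M)-\om\big|.
\]
These functions are Lipschitz in $W$. We claim that
\begin{equation}\label{E:rigidity}
\text{if $W$ is $g$-stationary in $N$ and $e(W)=0$, then $W=V$.}
\end{equation}
Indeed, such a $W$ is supported in $\spt\|V\|$ and equals $V$ near the other components. By the monotonicity formula it gives no mass to the singular set of $\Si$. By the constancy theorem \cite[41.1]{Simon}, it is a real multiple of $|\Si|$ in $N$. The total mass shows that the multiple is $m$.

Choose a small ball in $N'$, centered at a point $q\in\reg\Si$, which $\Si$ divides into two halves. Choose a closed ball $B$ inside one of the open halves. We may assume that the normal at $q$ pointing into this half is a point $\hat q$ of $\hS$.

By the relative isoperimetric inequality there is $\rho_*\in(0,1/3)$ such that, for every pair with $d\le3\rho_*$, the ratio $\Vol(\Om\cap B)/\Vol(B)$ is either at most $1/4$ or at least $3/4$. We call such a pair \emph{admissible} if
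\begin{itemize}
\item the ratio is at most $1/4$, in cases (I) and (II);
\item the ratio is at least $3/4$, in case (III).
\end{itemize}
Admissibility is preserved along continuous paths with $d\le3\rho_*$. Of the two sets bounded by a cycle with $d\le3\rho_*$, exactly one is admissible.

\subsection{Absence of critical pairs}
The comparison of sheets in the next lemma follows Zhou \cite[Section 4]{Zhou}; see also \cite{Li}.

\begin{lemma}[Key Lemma]\label{L:key}
For every small $r$ there is $\theta_0>0$ such that, for $0\le t\le\theta_0$ and $0<c\le\theta_0$, no admissible pair with $e\le\theta_0$ is $r$-critical for $\A_{t,c}$.
\end{lemma}

\begin{proof}
Suppose that $(W_j,\Om_j)$ is admissible and $r$-critical for $\A_{t_j,c_j}$, where $c_j>0$ and $t_j,c_j,e(W_j)\to0$. By \eqref{E:rigidity}, $W_j\to V$. Let $S_j$ be the $c_j$-hypersurface in $N'$ given by Lemma \ref{L:critical}. By the monotonicity formula, $S_j\to\Si$ in the Hausdorff sense on compact subsets of $N'$.

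\textbf{Part 1: the sheets.} Take a countable basis of balls in $N'$. After passing to a subsequence, in each of these balls $S_j$ is either stable for all large $j$ or unstable for all large $j$. Let $Y$ be the set of points that lie in no ball of the first kind. If $Y$ had $L$ points, small balls around them would form an $r$-family contradicting Lemma \ref{L:critical}. So $Y$ is finite. We also write $Y$ for its preimage in $\hS$. Since $n\ge2$, the manifold $\hS\setminus Y$ is connected.

By Theorem \ref{T:sheeting}, over any compact connected domain in $\hS\setminus Y$ and for large $j$, $S_j$ consists of normal graphs
\[
u_j^1\le\dots\le u_j^m,
\]
which converge smoothly to zero. Since $|S_j|=|\partial\Om_j|$, almost every normal segment alternately enters and leaves $\Om_j$ at these sheets. The mean curvature vector is nonzero and points into $\Om_j$. Hence $\Om_j$ lies on the same side of a given sheet over the whole domain.

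Near $\hat q$, the region above the top sheet is joined to $B$ in the complement of $S_j$. Therefore the region just above the top sheet lies outside $\Om_j$ in cases (I) and (II), and inside $\Om_j$ in case (III).

In case (I), take a domain containing both normals at some point. The two ends of a normal segment there lie outside $\Om_j$. So $m$ is even, a contradiction.

In the other two cases put $w_j=u_j^m-u_j^{m-1}\ge0$. With respect to the upward normal, the top two sheets have $g_{t_j}$-mean curvatures $c_j$ and $-c_j$ in case (II), and $-c_j$ and $c_j$ in case (III). Subtracting the two equations gives
\begin{equation}\label{E:difference}
\cL_jw_j=2c_j\ \text{ in case (II)},\qquad\cL_jw_j=-2c_j\ \text{ in case (III)}.
\end{equation}
Here the $\cL_j$ are linear elliptic operators whose coefficients converge locally smoothly to those of $\cL$.

\textbf{Part 2: case (II).} Fix $x_0\in\hS\setminus Y$. By the Harnack inequality and Schauder estimates, a subsequence of $w_j/(w_j(x_0)+c_j)$ converges locally smoothly on $\hS\setminus Y$ to a function $v\ge0$ with
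\[
\cL v=2\lambda,\qquad v(x_0)+\lambda=1,\qquad\lambda=\lim_j\frac{c_j}{w_j(x_0)+c_j}\ge0 .
\]
Thus $v\not\equiv0$, and $v>0$ by the strong maximum principle. A positive supersolution implies that $\hS\setminus Y$ is stable. Finite sets have zero capacity when $n\ge2$, so $\hS$ is stable. This is a contradiction.

\textbf{Part 3: case (III).} Let $\psi>0$ be a first eigenfunction of $\cL$ on $\hS$. Since $\lambda_1$ is simple, $\psi$ descends to $\Si$. Consider the tubes
\[
T_y=\{\exp_x(s\nu):x\in\Si,\ |s|\le y\psi(x)\}.
\]
For small $y>0$, the outward mean curvature of $\partial T_y$ is $\lambda_1y\psi+O(y^2)$. Since $f$ vanishes to infinite order on $\Si$, there are $a,y_0>0$ such that it is at least $ay$ in every metric $g_t$, for $0<y\le y_0$. We may assume $T_{y_0}\subset N'$.

For large $j$, $S_j\cap T_{y_0}$ lies in $T_{y_0/2}$. Let $y_j$ be the least $y$ for which it lies in $T_y$. By White's maximum principle \cite{White10}, a varifold with $c$-bounded first variation that lies in a smooth domain cannot touch the boundary at a point where the boundary has mean curvature greater than $c$. Hence $ay_j\le c_j$, and $0\le w_j\le Cc_j$.

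By \eqref{E:difference}, a subsequence of $w_j/c_j$ converges to a bounded function $v\ge0$ with $\cL v=-2$ on $\hS\setminus Y$. Being bounded, $v$ extends smoothly across $Y$. Then
\[
0\le\lambda_1\int_{\hS}v\psi=\int_{\hS}\psi\,\cL v=-2\int_{\hS}\psi<0,
\]
a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{T:multiplicity}}
Let $0<\rho\le\rho_*$. It suffices to verify Definition \ref{D:avoidable} with $3\rho$ in place of $\rho$.

\medskip\noindent\textbf{Step 1:} \textit{Choice of constants.}
By \eqref{E:rigidity} and compactness, there is $\theta_1>0$ such that the set of pairs
\[
\cR=\{\rho/4\le d\le3\rho,\ e\le\theta_1\}
\]
contains no pair that is stationary in $N$ for $\A_{0,0}$. Let $\Xi,s_0,\mu$ be given by Lemma \ref{L:tight} for $\cR$ and $(t_0,c_0)=(0,0)$.

Choose $r$ so small that $C_1r^n\le\rho/4$, and that moving a pair by $C_1r^n$ changes $e$ by at most $\theta_1/2$. Let $\theta_0\le\theta_1/2$ be given by the Key Lemma, and put $\theta=\theta_0/4$. Choose $\sigma\le\rho$ so that
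\[
b\le\frac{\theta}{16\La}\quad\text{and}\quad z<\theta\qquad\text{on }\B_\sigma(V).
\]
Given $\ep>0$, put
\[
\kappa=\frac{4\La\ep}{\theta},\qquad c=\frac{\ep}{4\Vol_{g_1}(M)},\qquad\A_t=\A_{t,c}.
\]
We take $\ep$ so small that $\kappa,c\le\min\{\theta_0,1\}$, that Lemma \ref{L:tight} applies to $\A_t$ for all $t\in[0,\kappa]$, and that
\begin{equation}\label{E:small}
11\La\ep\le\min\{\theta,\mu\rho\}.
\end{equation}
By \eqref{E:functional}, for $0\le t\le t'\le\kappa$,
\begin{equation}\label{E:monotone}
0\le\A_t-\|W\|(M)-tb\le\ep/4,\qquad\A_{t'}-\A_t\ge(t'-t)b .
\end{equation}

\medskip\noindent\textbf{Step 2:} \textit{The rotating line.}
Let $\Phi$ be as in Definition \ref{D:avoidable}. Lift it to a map $I^j\to\C$ with admissible values, still denoted $\Phi$, and put $m_0(x)=\M(\partial\Phi(x))\le\om+\La\ep$.

Call $t\in(0,\kappa]$ \emph{reachable} if there is a continuous homotopy from $\Phi$ to a map $\Psi$ with the following properties. Along the homotopy, $d<3\rho$ and the mass at $x$ is less than $m_0(x)+\ep$. At its end, for all $x$,
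\begin{align}
\A_t(\Psi(x))&<\om-2\La\ep+t\theta,\label{E:a}\\
\A_t(\Psi(x))+\mu\big(d(\Psi(x))-\rho\big)_+&<m_0(x)+\ep,\label{E:b}\\
z(\Psi(x))&<\theta.\label{E:c}
\end{align}
The values of such a $\Psi$ are admissible.

The number $\kappa$ is reachable, with $\Psi=\Phi$. Indeed $\A_\kappa(\Phi(x))\le m_0(x)+\ep/2$, while the right side of \eqref{E:a} equals $\om+2\La\ep$. On the other hand, if some $t\le\kappa/4$ is reachable, then \eqref{E:a} gives $\M(\partial\Psi(x))<\om-\La\ep$, and the proof is complete.

So suppose that the infimum $\tau$ of the reachable numbers is at least $\kappa/4$. The inequalities are strict and $I^j$ is compact. Hence, if $t$ is reachable, so is every slightly smaller number. It follows that $\tau$ is not reachable, and that $\tau+h$ is reachable for arbitrarily small $h>0$. We will show that $\tau-h$ is then reachable, which is a contradiction.

\medskip\noindent\textbf{Step 3:} \textit{The members that must be moved.}
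By the Key Lemma, Proposition \ref{P:deformation} applies to $\A_\tau$ and the compact set
\[
\K=\{\text{admissible pairs with }d\le\rho/2,\ e\le\theta_0\}.
\]
Let $\eta$ be the resulting constant, and put $s_1=\min\{s_0,\mu\rho/4\}$. Choose $h\in(0,\tau)$ such that $\tau+h$ is reachable and
\[
2h\theta<\min\{\eta,s_1\}.
\]
Let $\Psi$ be a corresponding map. By \eqref{E:monotone}, it also satisfies \eqref{E:b} with $t=\tau$.

Put $\ell=\om-2\La\ep+(\tau-h)\theta$. By \eqref{E:a} and compactness, there is $\gamma\in(0,(\tau-h)\theta)$ such that
\begin{equation}\label{E:slack}
\A_\tau(\Psi(x))\le\A_{\tau+h}(\Psi(x))<\ell+2h\theta-\gamma\qquad\text{for all }x .
\end{equation}
Define a compact set and an open set in $I^j$ by
\[
Q=\{\A_\tau\circ\Psi\ge\ell-\gamma\},\qquad O=\{\A_\tau\circ\Psi>\om-2\La\ep,\ b\circ\Psi<2\theta\}.
\]
On $Q$, \eqref{E:monotone} and \eqref{E:slack} give $hb\le\A_{\tau+h}-\A_\tau<2h\theta$. Hence $Q\subset O$.

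Let $x\in O$. By \eqref{E:b} and \eqref{E:small}, we have $d(\Psi(x))<2\rho$. By \eqref{E:monotone}, the mass of $\partial\Psi(x)$ is at least $\om-2\La\ep-2\kappa\theta-\ep/4\ge\om-11\La\ep$. It is also at most $\om+2\La\ep$. Together with \eqref{E:small} and \eqref{E:c}, this shows that
\begin{equation}\label{E:zone}
d(\Psi(x))<2\rho\quad\text{and}\quad e(\Psi(x))<4\theta=\theta_0\qquad\text{for }x\in O .
\end{equation}

\medskip\noindent\textbf{Step 4:} \textit{Moving them.}
Choose continuous functions $\chi_1,\chi_2:I^j\to[0,1]$ such that
\begin{itemize}
\item $\chi_1=1$ on $Q\cap\{d\circ\Psi\le\rho/2\}$, and $\spt\chi_1\subset O\cap\{d\circ\Psi<3\rho/4\}$;
\item $\chi_2=1$ on $Q$, and $\spt\chi_2\subset O$.
\end{itemize}
Let $H$ be the homotopy of $\Psi$ given by Proposition \ref{P:deformation}, with a small $\de<\gamma$. Put
\[
\Psi'(x)=H(x,\chi_1(x)),\qquad\Psi''(x)=\Xi_{s_1\chi_2(x)}\Psi'(x).
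\]
Scaling $\chi_1$, and then $\chi_2$, gives a homotopy from $\Psi$ to $\Psi''$ in two stages.

Each stage moves a value by at most $\rho/4$, and only points of $O$ are affected. So $d<3\rho$ throughout, by \eqref{E:zone}. The first stage affects only values with $d<3\rho/4$, which therefore stay in $\{d\le\rho\}$. It increases $\A_\tau$ and $z$ by at most $\de$. By Lemma \ref{L:tight}, the second stage does not increase $\A_\tau+\mu(d-\rho)_+$, and it leaves $z$ unchanged. Hence, for small $\de$, both \eqref{E:b} with $t=\tau$ and \eqref{E:c} hold along the whole homotopy. In particular the mass stays below $m_0(x)+\ep$.

It remains to bound $\A_\tau(\Psi''(x))$. If $x\notin Q$, it is less than $\ell-\gamma+\de<\ell$. If $x\in Q$, there are two possibilities.
\begin{itemize}
\item If $d(\Psi(x))\le\rho/2$, then $\Psi(x)\in\K$ by \eqref{E:zone}. The first stage lowers $\A_\tau$ by at least $\eta$.
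\item If $d(\Psi(x))>\rho/2$, then $\Psi'(x)\in\cR$ by \eqref{E:zone} and the choice of $r$. The second stage lowers $\A_\tau$ by at least $s_1$.
\end{itemize}
In either case \eqref{E:slack} gives
\[
\A_\tau(\Psi''(x))<\ell+2h\theta-\gamma-\min\{\eta,s_1\}+\de<\ell .
\]
Since $\A_{\tau-h}\le\A_\tau$, the map $\Psi''$ satisfies \eqref{E:a}--\eqref{E:c} with $t=\tau-h$. So $\tau-h$ is reachable. This contradiction proves the theorem.\qed

\section{Application to the volume spectrum}\label{S:spectrum}

\begin{proposition}\label{P:gluing}
Some varifold of mass $\om$ is not avoidable.
\end{proposition}

\begin{proof}
Suppose that every element of the compact set $\mathcal V=\{V:\|V\|(M)=\om\}$ is avoidable.

\medskip\noindent\textbf{Step 1:} \textit{Uniform constants.}
For a given $\rho$, the constants in Definition \ref{D:avoidable} can be chosen independently of $V\in\mathcal V$. To see this, let $\sigma_V\le\rho/2$ be a constant that works for $V$ and $\rho/2$. Cover $\mathcal V$ by finitely many balls $\B_{\sigma_V/2}(V)$. Then take $\sigma$ to be the least of their radii, and $\ep_0$ the least of the corresponding constants.

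Set $\rho_{k+1}=1$. For $j=k,\dots,0$, choose $\rho_j\le\rho_{j+1}$ to be a uniform value of $\sigma$ for $\rho=\rho_{j+1}/2$. Choose $\eta>0$ so that every varifold with mass in $[\om-\eta,\om+\eta]$ is within $\rho_0/8$ of $\mathcal V$. Fix $\ep<\eta/\La$, smaller than all the constants $\ep_0$ involved.

Take a continuous $k$-sweepout $\Phi:X\to\Z$, with $X$ a $k$-dimensional cubical complex and $\max\M(\Phi)\le\om+\ep$. Subdivide $X$ so that $|\Phi|$ varies by less than $\rho_0/8$ on each cell. Let $X'$ be the subcomplex consisting of the cells on which $\max\M(\Phi)\ge\om-\eta$, together with their faces. For each cell $\alpha$ of $X'$ choose $V_\alpha\in\mathcal V$ with $|\Phi|(\alpha)\subset\B_{\rho_0/4}(V_\alpha)$. If $\beta$ is a face of $\alpha$, then $\F(V_\alpha,V_\beta)<\rho_0/2$.

\medskip\noindent\textbf{Step 2:} \textit{Induction on skeleta.}
We construct a continuous homotopy $G:X\times I\to\Z$ with $G(\cdot,0)=\Phi$ such that, for every $j$-cell $\alpha$,
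\begin{enumerate}[label=(\alph*)]
\item $\M(G)\le\max_\alpha\M(\Phi)+(j+1)\ep$ on $\alpha\times I$;
\item if $\alpha\subset X'$, then $|G|\in\B_{\rho_{j+1}/2}(V_\alpha)$ on $\alpha\times I$, and $\M(G)\le\om-(\La-j)\ep$ on $\alpha\times\{1\}$.
\end{enumerate}
Suppose that $G$ is defined over the cells of dimension less than $j$, and let $\alpha$ be a $j$-cell. Then $G$ is defined on the $j$-disc
\[
D=(\alpha\times\{0\})\cup(\partial\alpha\times I).
\]
If $\alpha\not\subset X'$, extend $G$ using a retraction of $\alpha\times I$ onto $D$. Then (a) holds.

Suppose that $\alpha\subset X'$. On $D$ we have $|G|\in\B_{\rho_j}(V_\alpha)$ and
\[
\M(G)\le\max_\alpha\M(\Phi)+j\ep\le\om+\La\ep .
\]
On $\partial D=\partial\alpha\times\{1\}$ we have $\M(G)\le\om-(\La-j+1)\ep$. Since $V_\alpha$ is avoidable, Definition \ref{D:avoidable} gives a homotopy $H$ of $G|_D$. Identify $\alpha\times I$ with $D\times I$ so that $D$ corresponds to $D\times\{0\}$ and $\alpha\times\{1\}$ corresponds to $(\partial D\times I)\cup(D\times\{1\})$. Extend $G$ by $H$. The three properties of $H$ give (a) and (b).

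\medskip\noindent\textbf{Step 3:} \textit{Conclusion.}
By (b), $\M(G(\cdot,1))\le\om-\ep$ on $X'$. By (a), $\M(G(\cdot,1))\le\om-\eta+\La\ep<\om$ on every other cell. But $G(\cdot,1)$ is homotopic to $\Phi$, so it is a $k$-sweepout. This contradicts the definition of $\om$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $V$ be a varifold of mass $\om$ that is not avoidable. By Lemmas \ref{L:regular} and \ref{L:index}, $V=\sum m_i|\Si_i|$ is a realization \eqref{E:realization} with $\sum_i\ind(\Si_i)\le k$. By case (I) of Theorem \ref{T:multiplicity}, its one-sided components have even multiplicity. So every component that fails (a) has $m_i\ge2$. By case (II), its two-sided cover is stable. If the component is smooth, case (III) shows that the lowest Jacobi eigenvalue of the cover is zero.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $\Ric_g>0$. The singular set of $\Si_i$ has zero $\mathcal H^{n-2}$-measure, and $\Si_i$ has Euclidean area growth at small scales. Hence there are compactly supported functions $\varphi_j$ on $\hS_i$ with $0\le\varphi_j\le1$, $\varphi_j\to1$ and $\int|\nabla\varphi_j|^2\to0$. These make the second variation negative for large $j$, so alternative (b) of Theorem A does not occur. By the Frankel property for minimal hypersurfaces with optimal regularity \cite[Section 2]{Zhou17}, there is only one component. The asymptotic formula is then the Weyl law \cite{LMN}. This proves (a).

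In a bumpy metric no smooth closed immersed minimal hypersurface has a nontrivial Jacobi field \cite{White17}. Applying this to $\hS_i$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem C]
Components satisfying alternative (b) of Theorem A contribute zero to the sum. Each remaining component is two-sided with $m_i=1$, and contributes $\ind(\Si_i)$.
\end{proof}

\appendix
\section{Choosing disjoint supports}

The following is a version of the selection lemma of Pitts \cite[4.9]{Pitts}.

\begin{lemma}\label{L:selection}
Suppose that each vertex of a finite graph has at most $L-1$ neighbors and is assigned an $r$-family. Then one can choose a member of each family so that adjacent vertices receive disjoint sets.
\end{lemma}

\begin{proof}
Among all sets still available to the untreated vertices, take a set $U$ of least diameter and give it to its vertex. For each untreated neighbor, $U$ meets at most one available set. Indeed, if it met both $U_a$ and $U_b$, then
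\[
\dist(U_a,U_b)\le\diam U\le\min\{\diam U_a,\diam U_b\},
\]
contrary to the definition of an $r$-family. Discard that set, if there is one, and repeat. Each vertex loses at most $L-1$ of its $L$ sets, so the process treats every vertex.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bellettini} C. Bellettini, \emph{Multiplicity-1 minmax minimal hypersurfaces in manifolds with positive Ricci curvature}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{BCW} C. Bellettini, O. Chodosh and N. Wickramasekera, \emph{Curvature estimates and sheeting theorems for weakly stable CMC hypersurfaces}, Adv. Math. 352 (2019).

\bibitem{BW} C. Bellettini and N. Wickramasekera, \emph{Stable prescribed-mean-curvature integral varifolds of codimension 1: regularity and compactness}, arXiv:1902.09669.

\bibitem{CLW} A. Carlotto, Y. Li and Z. Wang, \emph{Non-persistence of strongly isolated singularities, and geometric applications}, arXiv:2411.12677.

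\bibitem{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020).

\bibitem{Dey} A. Dey, \emph{Existence of multiple closed CMC hypersurfaces with small mean curvature}, J. Differential Geom. 125 (2023); arXiv:1910.00989.

\bibitem{Gromov} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003).

\bibitem{Guth} L. Guth, \emph{Minimax problems related to cup powers and Steenrod squares}, Geom. Funct. Anal. 18 (2009).

\bibitem{Ilmanen} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. Partial Differential Equations 4 (1996).

\bibitem{Li} Y. Li, \emph{An improved Morse index bound of min-max minimal hypersurfaces}, Calc. Var. Partial Differential Equations 62 (2023); arXiv:2007.14506.

\bibitem{LW} Y. Li and Z. Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, arXiv:2205.01047.

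\bibitem{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).

\bibitem{LLWWWW} Y. Liu, T. Luo, K. Wang, J. Wei, Y. Wei and K. Wu, \emph{Sheeting property and rigidity for stable solutions to the Allen--Cahn equation}, arXiv:2610.08499.

\bibitem{MN16} F. C. Marques and A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016).

\bibitem{MN17} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).

\bibitem{MN21} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces}, Adv. Math. 378 (2021); arXiv:1803.04273.

\bibitem{Pitts} J. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.

\bibitem{RL} A. Ram\'irez-Luna, \emph{Orientability of min-max hypersurfaces in manifolds of positive Ricci curvature}, preprint, 2019.

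\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{Simon} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Song} A. Song, \emph{A dichotomy for minimal hypersurfaces in manifolds thick at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem{WZ} Z. Wang and X. Zhou, \emph{Min-max minimal hypersurfaces with higher multiplicity}, arXiv:2201.06154.

\bibitem{White10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).

\bibitem{White17} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).

\bibitem{Zhou17} X. Zhou, \emph{Min-max hypersurface in manifold of positive Ricci curvature}, J. Differential Geom. 105 (2017).

\bibitem{Zhou} X. Zhou, \emph{On the Multiplicity One Conjecture in min-max theory}, Ann. of Math. 192 (2020); arXiv:1901.01173.

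\bibitem{ZZ} X. Zhou and J. Zhu, \emph{Min-max theory for constant mean curvature hypersurfaces}, Invent. Math. 218 (2019).

\end{thebibliography}

\end{document}
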